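# The KdV equation on the half-line is globally well-posed in $H^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Korteweg–de Vries equation on the right half-line is globally well-posed for initial data in $H^{-1}$ and Dirichlet data in $L^2_{\rm loc}$, and in $H^s\times H^{(s+1)/3}_{\rm loc}$ for all $-1\le s<0$. No smallness or decay is assumed. The Robin and Neumann problems are locally well-posed in $H^{-1}\times H^{-1/3}$. The threshold $s=-1$ is sharp in every case. Previously, local well-posedness in these scales was unknown below $s=-3/4$, and global well-posedness was unknown below $s=0$.

## 1. Introduction

We study real solutions of
$$q_t+q_{xxx}=6qq_x\quad(t,x>0),\qquad q(0,\cdot)=q_0,\qquad q(\cdot,0)=g.\tag{1}$$
We also consider the Robin condition, which is the Neumann condition when $\gamma=0$:
$$q_x(\cdot,0)+\gamma q(\cdot,0)=\varphi .\tag{2}$$
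The substitution $u=-6q$ gives $u_t+u_{xxx}+uu_x=0$. For $q_0\in H^s(\mathbb R_+)$, the natural boundary data are $g\in H^{(s+1)/3}$ and $\varphi\in H^{s/3}$.

### Previous results

Colliander and Kenig [CK] proved local well-posedness of (1) at $s=0$. Holmer [H] and Bona, Sun and Zhang [BSZ1] reached $s>-3/4$, and Cavalcante [C] recently reached $s=-3/4$. For exponentially decaying data, and with a transport term in the equation, [BSZ2] gives local results for $s>-1$. Global well-posedness is known for $s\ge0$, with a small loss of boundary regularity when $s<1$, by Faminskii [Fa].

For (2), Himonas and Yan [HY] proved local well-posedness for $s>-3/4$. Gallego and Kwak [GK] extended this to dispersion of order $2j+1$ and $s>-j+\frac14$.

On the whole line, Killip and Vişan [KV] proved global well-posedness in $H^{-1}$, which is sharp by Molinet [M]. The flow there is not uniformly continuous on bounded sets below $-3/4$ [CCT]. The proof in [KV] uses conservation laws and commuting flows, and a boundary destroys both.

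### New results

Let
$$\mathcal Z_T=C([0,T];H^{-1}(\mathbb R_+))\cap C([0,\infty)_x;L^2(0,T)),$$
where the second space carries the topology of locally uniform convergence in $x$.

**Theorem A.** *Let $T>0$ be arbitrary.*

1. *The solution map of (1) extends uniquely from $C_c^\infty(\mathbb R_+)\times C_c^\infty(0,T)$ to a continuous map*
$$\Phi:H^{-1}(\mathbb R_+)\times L^2(0,T)\to\mathcal Z_T.$$
*Each $q=\Phi(q_0,g)$ solves the equation in distributions and attains both data.*
2. *With $A=\|q_0\|_{H^{-1}}+\|g\|_{L^2(0,T)}$, for every $\eta>0$,*
$$\sup_{0\le t\le T}\|q(t)\|_{H^{-1}}\le C_\eta(1+T)^\eta(1+A)^{2+\eta}A .$$
3. *For $-1<s<0$, $\Phi$ is continuous from $H^s(\mathbb R_+)\times H^{(s+1)/3}(0,T)$ to $C([0,T];H^s(\mathbb R_+))$.*

These solutions have a distributional trace $q_x(\cdot,0)$; see Section 8.

**Theorem B.** *Let $\gamma\in\mathbb R$ and $R>0$. There is $T\in(0,1]$ with the following property. If $\|q_0\|_{H^{-1}}+\|\varphi\|_{H^{-1/3}(0,1)}\le R$, there is exactly one $g\in L^2(0,T)$ for which $q=\Phi(q_0,g)$ satisfies (2) on $(0,T)$. The map $(q_0,\varphi)\mapsto q\in\mathcal Z_T$ is continuous.*

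**Theorem C.** *Let $s<-1$. On no time interval is the Dirichlet solution map continuous from the $H^s\times H^{(s+1)/3}$ topology to space-time distributions. The same holds for the Robin solution map and $H^s\times H^{s/3}$.*

As in [KV], uniqueness means uniqueness among limits of smooth solutions. We do not claim uniqueness among all distributional solutions.

### Method

The Gardner transform [MGK] converts (1) into an $L^2$ problem with a nonlinear Robin condition. Its use at low regularity on the line goes back to [CCT]; see also [BK, KKL]. We subtract the transform of a whole-line solution. The remainder decays exponentially in $x$, and in exponential weights the Airy flow is parabolic [K]. This gives the local theory.

The main new step is the global bound. The Gardner mass has a boundary flux of indefinite sign, which involves unknown traces. We combine the masses at two spectral parameters with a boundary correction. The flux of this combination is negative definite at low time frequencies. At all other frequencies it is negative on the traces permitted by the global relation of Fokas [Fo]. This controls small solutions for times longer than any power of their inverse size, and scaling then handles large data.

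### Results used

**(F)** [Fa] For $(q_0,g)\in C_c^\infty(\mathbb R_+)\times C_c^\infty(0,T)$, problem (1) has a unique solution in $C^\infty([0,T];H^\infty(\mathbb R_+))$.

**(KV)** [KV, Theorems 1.1, 1.2] If the initial data of a sequence of Schwartz solutions on $\mathbb R$ converge in $H^{-1}$, then the solutions converge in $C([-T,T];H^{-1})$ and in $L^2_{\rm loc}(\mathbb R^2)$.

**(KPV)** [KPV, §3] The Duhamel solution of $y_t+y_{xxx}=F+\partial_xF_1$, $y(0)=y_0$, on $\mathbb R$ satisfies
$$\|y\|_{L^\infty_tL^2_x}+\|y_x\|_{L^\infty_xL^2_t}\lesssim\|y_0\|_2+\|F\|_{L^1_tL^2_x}+\|F_1\|_{L^1_xL^2_t}.\tag{3}$$

Constants $C$ without subscripts are absolute.

## 2. The Gardner transform

Let $J=\mathbb R$ or $\mathbb R_+$ and $k\ge1$. Let $\|q\|_{(k)}$ be the norm dual to $(\|\phi'\|_2^2+k^2\|\phi\|_2^2)^{1/2}$ on $H^1_0(J)$. We take $\|q\|_{H^{-1}}=\|q\|_{(1)}$, so that $\|q\|_{(k)}\le\|q\|_{H^{-1}}\le k\|q\|_{(k)}$.

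The equation is invariant under $q^{[\lambda]}(t,x)=\lambda^{-2}q(\lambda^{-3}t,\lambda^{-1}x)$, and for $\lambda\ge1$,
$$\|q^{[\lambda]}(\lambda^3t)\|_{H^{-1}}=\lambda^{-1/2}\|q(t)\|_{(\lambda)},\qquad\|g^{[\lambda]}\|_{L^2(0,\lambda^3T)}=\lambda^{-1/2}\|g\|_{L^2(0,T)}.\tag{4}$$

**Lemma 1.** *If $\|q\|_{H^{-1}(J)}\le1/8$, there is a unique $r_k$ with $\|r_k\|_{L^2(J)}\le1/4$ and*
$$q=r_k'-kr_k+r_k^2.\tag{5}$$
*The map $q\mapsto r_k$ is smooth and bi-Lipschitz, and $\big|\|r_k\|_2-\|q\|_{(k)}\big|\le\|r_k\|_2^2$.*

*Proof.* With the above norm, $\partial+k$ is an isometry of $H_0^1(J)$ onto $L^2(J)$. By duality, $\partial-k:L^2\to H^{-1}$ has an inverse $R_k$ with $\|R_kq\|_2=\|q\|_{(k)}$. On functions, $R_kq(x)=-\int_x^\infty e^{k(x-y)}q(y)\,dy$, so $\|R_k\|_{L^1\to L^2}\le1$. Hence $r\mapsto R_k(q-r^2)$ is a contraction of the stated ball, and all the claims follow. ∎

Call a solution $q\in C^\infty([0,T];H^\infty(\mathbb R_+))$ of KdV *regular* if each of its derivatives is $O(e^{-ax})$ for every $a$, uniformly in $t$.

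This decay is automatic if $e^{ax}q(0)\in L^2$ for all $a$. Indeed, for $\phi=e^{ax}/(1+e^{a(x-L)})$, integration by parts bounds $\frac d{dt}\int\phi q^2$ by a multiple of $1+\int\phi q^2$, uniformly in $L$. Let $L\to\infty$ and interpolate with $H^\infty$. In particular, the solutions in (F) are regular.

Suppose $q$ is a regular solution, or a Schwartz solution on $\mathbb R$, with $\|q(t)\|_{H^{-1}}\le1/8$. Iterating $r_k=R_k(q-r_k^2)$ gives $r_k\in C^\infty_tH^\infty_x$. Viewing (5) as a linear equation with coefficient $k-r_k$, and using $|\int_x^yr_k|\le\frac14|y-x|^{1/2}$, we get
$$|r_k(x)|\le C\int_x^\infty e^{-k(y-x)/2}|q(y)|\,dy.\tag{6}$$
So $r_k$ inherits the decay of $q$.

Gardner's identity is
$$q_t+q_{xxx}-6qq_x=(\partial_x-k+2r_k)\big[\partial_tr_k+\partial_x^3r_k-\partial_x(2r_k^3-3kr_k^2)\big].$$
The first-order operator on the right has no nonzero bounded function in its kernel. Therefore
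$$\partial_tr_k+\partial_x^3r_k=\partial_x(2r_k^3-3kr_k^2),\tag{7}$$
$$\partial_t(r_k^2)=\partial_x\big[-\partial_x^2(r_k^2)+3(\partial_xr_k)^2+3r_k^4-4kr_k^3\big].\tag{8}$$

We write $r=r_1$ and $f(r)=2r^3-3r^2$. Whole-line solutions are denoted by $p$, and their transforms by $v_k$ and $v=v_1$.

## 3. A linear Robin problem

Work on a time interval of length at most $S$, where $S\ge1$. With $I_j=[j,j+1]$, set
$$\|z\|_{V_j}=\|z\|_{L^\infty_tL^2(I_j)}+\|z_x\|_{L^2_tL^2(I_j)},\qquad\|z\|_V=\sup_{j\in\mathbb Z}\|z\|_{V_j},$$
$$\|z\|_{X_a}=\sup_{j\ge0}e^{aj}\|z\|_{V_j},\qquad\|F\|_{Y_a}=\sup_{j\ge0}e^{aj}\|F\|_{L^1_tL^2(I_j)},$$
$$\|z\|_W=\|z\|_{L^\infty_tL^2(\mathbb R_+)}+\sup_{x>0}\|z_x(\cdot,x)\|_{L^2_t}.$$

On a unit interval, $\|z\|_\infty^2\lesssim\|z\|_2\|z\|_{H^1}$. Thus $\|z\|_{L^4_tL^\infty(I_j)}\le C_S\|z\|_{V_j}$. By Hölder's inequality, each of
$$\|z_1\partial_xz_2\|_{L^1_tL^2(I_j)},\qquad\|z_1z_2\partial_xz_3\|_{L^1_tL^2(I_j)},\qquad\|z_1z_2\|_{L^2_tL^\infty(I_j)}\tag{9}$$
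is at most $C_S$ times the product of the norms $\|z_i\|_{V_j}$.

Consider
$$z_t+z_{xxx}=F,\qquad z(0)=z_0,\qquad(z_x-z)(\cdot,0)=h.\tag{10}$$
A *weak solution* is a function $z\in L^2(0,S;H^1(\mathbb R_+))$ such that
$$\iint(-z\psi_t+z_x\psi_{xx}-F\psi)+\int\big(h+z(t,0)\big)\psi_x(t,0)\,dt=\int z_0\psi(0,x)\,dx$$
for all $\psi\in C_c^\infty([0,S)\times[0,\infty))$ with $\psi(\cdot,0)=0$.

**Lemma 2.** *Let $a>0$, $h\in L^2(0,S)$, $e^{ax}z_0\in L^2$ and $F\in Y_a$. Then (10) has a unique weak solution, and*
$$\|z\|_W\le C\|h\|_2+C_S\big(\|z_0\|_2+\|F\|_{L^1_tL^2_x}\big),\tag{11}$$
$$\|z\|_{X_a}\le C_{a,S}\big(\|h\|_2+\|e^{ax}z_0\|_2+\|F\|_{Y_a}\big).\tag{12}$$
*The same constants work on shorter intervals.*

*Proof.* *Uniqueness.* Extend a solution with zero data by zero to $t<0$, and mollify in time. The result lies in $C^\infty_tH^4_x$, and $u=z_x-z$ vanishes at $x=0$. Then $\frac d{dt}\|u\|_2^2=-u_x(t,0)^2\le0$. So $u=0$, and hence $z=0$.

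*Existence.* Extend all data by zero. Let $y$ be the whole-line solution with data $z_0,F$. For $\zeta=\beta+i\tau$ with $\beta\ge0$, let $\tilde h(\zeta)=\int e^{-\zeta t}h\,dt$, and put
$$\mathcal Bh(t,x)=-\frac1{2\pi}\int_{\mathbb R}e^{\zeta t-\zeta^{1/3}x}\,\frac{\tilde h(\zeta)}{1+\zeta^{1/3}}\,d\tau .$$
We use the principal root, so $\operatorname{Re}\zeta^{1/3}\ge\frac{\sqrt3}2|\zeta|^{1/3}$. By Cauchy's theorem, $\mathcal Bh$ is independent of $\beta$ and vanishes for $t\le0$. Set
$$z=y+\mathcal B\big(h-(y_x-y)(\cdot,0)\big),\tag{13}$$
with the trace cut off to $(0,S)$.

Take $\beta=0$. Plancherel's theorem gives $\|\partial_x\mathcal Bh(\cdot,x)\|_2\le\|h\|_2$. Substituting $\tau=\xi^3$,
$$|\mathcal Bh(t,x)|\lesssim\int e^{-\sqrt3|\xi|x/2}\,|\xi\,\tilde h(i\xi^3)|\,d\xi .$$
The Laplace transform is bounded on $L^2(\mathbb R_+)$, so $\|\mathcal Bh\|_W\le C\|h\|_2$. Together with (3), this proves (11). Approximating the data of each summand in (13) by $C_c^\infty$ functions shows that $z$ satisfies the weak formulation.

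*Weights.* Choose $\beta$ so large that $\operatorname{Re}\zeta^{1/3}\ge a+\frac12|\zeta|^{1/3}$. For $x\ge1$, Cauchy–Schwarz bounds $\mathcal Bh$ and $\partial_x\mathcal Bh$ pointwise by $C_{a,S}e^{-ax}\|h\|_2$. It remains to estimate $y$.

The operator $e^{ax}e^{-t\partial^3}e^{-ax}$ is a Fourier multiplier of modulus $e^{a^3t-3a\xi^2t}$. Hence
$$\|e^{ax}y\|_{L^\infty_tL^2_x\cap L^2_tH^1_x}\le C_{a,S}\big(\|e^{ax}z_0\|_2+\|e^{ax}F\|_{L^1_tL^2_x}\big).$$
Apply this with the exponents $a/2$ and $3a/2$ to the solution $y_i$ generated by $F1_{I_i}$. We obtain
$$e^{aj}\|y_i\|_{V_j}\le C_{a,S}e^{-a|i-j|/2}\|F\|_{Y_a}.$$
Summing in $i$ proves (12). ∎

## 4. Local theory

**Lemma 3.** *Let $p,\tilde p$ be Schwartz solutions on $\mathbb R$ whose initial $H^{-1}$ norms are at most $1/16$. Then $\|v_k(t)\|_2$ is constant. On any time interval of length at most $S$,*
$$\|v\|_V\le C_S\|v(0)\|_2,\qquad\sup_x\|p(\cdot,x)\|_{L^2_t}\le CS^{1/2}\|v(0)\|_2,\tag{14}$$
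$$\sup_{x\in I_j}\big\|(v-\tilde v,\ v_x-\tilde v_x,\ p-\tilde p)(\cdot,x)\big\|_{L^2_t}\le C_S\sum_{|i-j|\le1}\|v-\tilde v\|_{V_i}.\tag{15}$$
*If a sequence of such initial data is Cauchy in $H^{-1}$, the transforms $v$ are Cauchy in $C_tL^2_x$ and in each $V_j$.*

*Proof.* Conservation follows from (8). By Lemma 1 it keeps $\|p(t)\|_{H^{-1}}$ below $1/8$. Integrating (8) against $\tanh(x-j)$ and using $4v^3-3v^4\le\frac43v^2$ gives the first bound in (14).

Let $d=v-\tilde v$, and let $\chi\in C_c^\infty(j-1,j+2)$ equal $1$ near $I_j$. Then
$$(\partial_t+\partial_x^3)(\chi d)=\chi\,\partial_x\big(f(v)-f(\tilde v)\big)+\chi'''d+3(\chi'd_x)_x.\tag{16}$$
Now (3), (5) and (9) give (15). Taking $\tilde p=0$ and summing over unit time intervals gives the second bound in (14).

For the last claim, (KV) and Lemma 1 give convergence in $C_tL^2_x$. Since $v$ is bounded in $L^2_tL^\infty(I_j)$, the squares $v^2$ converge in $L^2_tL^2(I_j)$. By (KV), so does $v_x=p+v-v^2$. ∎

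Let $q$ be a regular solution with small data $(q_0,g)$. Choose a Schwartz function $p_0$ that equals $q_0$ on $\mathbb R_+$ and whose $L^2$ distance from the odd extension of $q_0$ is at most $\|q_0\|_{H^{-1}}$. This distance can be taken arbitrarily small. Then
$$\|p_0\|_{(k)}\le3\|q_0\|_{(k)}\qquad\text{for all }k\ge1.$$

Let $p$ be the whole-line solution with datum $p_0$. Its restriction to $t,x\ge0$ is regular. Set $w=r-v$. By Lemma 1, $w(0)=0$. By (5) and (7), $w$ solves (10) with
$$F=\partial_x\big(f(v+w)-f(v)\big),\qquad h=G-\big[w(2v+w)\big]_{x=0},\qquad G=g-p(\cdot,0).\tag{17}$$

**Proposition 4.** *For each $S\ge1$ there is $\delta_S>0$ with the following properties. Let $q$ be regular on $[0,S']$, $S'\le S$, with $\delta:=\|q_0\|_{H^{-1}}+\|g\|_2\le\delta_S$. Then*
$$\sup_t\|q(t)\|_{H^{-1}}\le CS^{1/2}\delta,\qquad\|w\|_{X_2}+\|r\|_{X_0}+\|r\|_W\le C_S\delta.\tag{18}$$
*A sequence of such solutions whose data are Cauchy in $H^{-1}\times L^2$ is Cauchy in $\mathcal Z_{S'}$.*

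*Proof.* Each term of $F$ and of $h-G$ is at least quadratic and contains $w$ or $w_x$. As long as $\|q(t)\|_{H^{-1}}\le1/8$ and $\|w\|_{X_2}\le1$, (9) and (14) give
$$\|F\|_{Y_2}+\|h-G\|_2\le C_S\big(\delta+\|w\|_{X_2}\big)\|w\|_{X_2},\qquad\|G\|_2\le CS^{1/2}\delta .$$
The norm $\|w\|_{X_2}$ on $[0,t]$ is continuous in $t$ and vanishes at $t=0$. A continuity argument using (11) and (12) gives
$$\|w\|_{X_2}\le C_S\delta,\qquad\|w\|_W\le CS^{1/2}\delta+C_S\delta^2,$$
and in particular keeps $\|q(t)\|_{H^{-1}}$ below $1/8$. With Lemma 3, this proves (18).

Take two solutions with data of size at most $\delta$, and put
$$\Delta=\sup_{j\ge-1}e^{-j}\|v-\tilde v\|_{V_j}.$$
By (9) and (18),
$$\|F-\tilde F\|_{L^1_tL^2(I_j)}\le C_S\delta\big(\|w-\tilde w\|_{V_j}+e^{-2j}\|v-\tilde v\|_{V_j}\big).$$
The boundary term is estimated in the same way, so
$$\|F-\tilde F\|_{Y_1}+\|(h-G)-(\tilde h-\tilde G)\|_2\le C_S\delta\big(\|w-\tilde w\|_{X_1}+\Delta\big).\tag{19}$$
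Lemma 2 and absorption give
$$\|w-\tilde w\|_{X_1}+\|w-\tilde w\|_W\le C_S\big(\|G-\tilde G\|_2+\Delta\big).\tag{20}$$
By (15), $\|G-\tilde G\|_2\le\|g-\tilde g\|_2+C_S\Delta$.

For a Cauchy sequence of data, choose the extensions $p_0$ to be Cauchy in $H^{-1}(\mathbb R)$. Lemma 3 shows that $\Delta\to0$. By (20), $r$ is Cauchy in $C_tL^2_x$, so $q$ is Cauchy in $C_tH^{-1}$. Finally, $q=p+w_x-w+w(2v+w)$ is Cauchy in $C(I_j;L^2_t)$ by (9), (15) and (20). ∎

## 5. The long-time estimate

Let $q$ be regular, with $\|q(t)\|_{H^{-1}}\le\epsilon$ and $\epsilon$ small. Define the following functions of time:
$$m=r(t,0),\qquad n=\big(r_{xx}-f(r)\big)(t,0),\qquad\sigma=(r_2-r)(t,0),\qquad\ell=-\int_0^\infty e^{-2x}r\,dx .$$
By (5), $(r_2-r)'=(2-r-r_2)(r_2-r)+r$. Hence
$$\sigma=-\int_0^\infty\exp\Big(-2x+\int_0^x(r+r_2)\Big)\,r\,dx .$$
Since $|\int_0^x(r+r_2)|\lesssim\epsilon\sqrt x$,
$$|\sigma|\lesssim\|e^{-x}r\|_2\lesssim\epsilon,\qquad|\sigma-\ell|\lesssim\epsilon\|e^{-x}r\|_2.\tag{21}$$

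Our functional is
$$E=8\|r_2\|_2^2-\|r\|_2^2+8P(\sigma),\qquad P(\sigma)=\int_0^\sigma\frac{2y}{1-2y}\,dy .$$
Here $0\le P(\sigma)\lesssim\sigma^2$. Lemma 1 and $\|q\|_{(2)}\ge\frac12\|q\|_{(1)}$ give, for small $\epsilon$,
$$\tfrac12\|r\|_2^2\le E\le C\|r\|_2^2.\tag{22}$$

**Lemma 5.** *The following identity holds:*
$$\dot E=7\big[2mn-(m+g)^2+2gm^2\big]+8\,\frac{3m^2-6m\sigma-12\sigma^2-6g\sigma(1-\sigma)}{1-2\sigma}.$$

*Proof.* Write $m_k=r_k(t,0)$, $g_1=q_x(t,0)$ and $g_2=q_{xx}(t,0)$. Differentiating (5) gives
$$\partial_x^2r_k-2r_k^3+3kr_k^2=q_x+(k-2r_k)q+k^2r_k.\tag{23}$$
Substituting (5) and (23) into (8) and (7),
$$\frac d{dt}\|r_k\|_2^2=2m_kg_1+(k^2-2g)m_k^2-g^2,$$
$$\dot m_k=-g_2-(k-2m_k)g_1+(2g-k^2)(g+km_k-m_k^2).$$
By (23), $n=g_1+(1-2m)g+m$. So $\frac d{dt}\|r\|_2^2$ equals the square bracket in the statement.

Put $\Lambda=4m_2^2-m^2-2g(m_2^2-m^2)$. Subtracting the case $k=1$ from the case $k=2$,
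$$\frac d{dt}\big(\|r_2\|_2^2-\|r\|_2^2\big)=2\sigma g_1+\Lambda,$$
$$\dot\sigma=-(1-2\sigma)g_1+\Lambda-7m-8\sigma-3g+2g(m+2\sigma).$$
The trace $g_1$ therefore cancels from the derivative of $B:=\|r_2\|_2^2-\|r\|_2^2+P(\sigma)$:
$$\begin{aligned}(1-2\sigma)\dot B&=\Lambda+2\sigma\big[-7m-8\sigma-3g+2g(m+2\sigma)\big]\\&=3m^2-6m\sigma-12\sigma^2-6g\sigma(1-\sigma).\end{aligned}$$
Since $E=7\|r\|_2^2+8B$, the lemma follows. ∎

When $g=0$, the quadratic part of $\dot E$ is the following form, which we extend to complex arguments:
$$Q(m,n,\ell)=14\operatorname{Re}(\bar mn)+17|m|^2-48\operatorname{Re}(\bar m\ell)-96|\ell|^2 .$$
This form is indefinite. The next lemma shows that the equation makes it negative at every time frequency, up to errors controlled by the forcing and the boundary datum.

**Lemma 6.** *There are absolute constants $a_0\in(0,\frac12]$ and $c>0$ with the following property. Let $\tau\in\mathbb R$ and $\xi=|\tau|^{1/3}$. Let $u,\phi_0,\phi_1$ be complex Schwartz functions on $[0,\infty)$ with*
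$$u'''+i\tau u=\phi_1'+\phi_0.$$
*Set*
$$m=u(0),\quad n=(u''-\phi_1)(0),\quad b=u'(0)-u(0),\quad\ell=-\int_0^\infty e^{-2x}u\,dx,$$
$$\Theta=\langle\xi\rangle|m|+\langle\xi\rangle^{-1}|n|,\qquad\mathcal E_a=|b|+\|e^{-ax}\phi_0\|_2+\|e^{-ax}\phi_1\|_2 .$$
*Then*
$$Q(m,n,\ell)\le-c\,\Theta^2+C\mathcal E_{a_0}^2,\tag{24}$$
$$\|e^{-ax}(u,u')\|_2\le C_a\big(\Theta+\mathcal E_{a/2}\big)\qquad(0<a\le a_0).\tag{25}$$

*Proof.* Taking the Laplace transform in $x$ gives the global relation
$$(z^3+i\tau)\tilde u(z)=n+(z+z^2)m+zb+z\tilde\phi_1(z)+\tilde\phi_0(z),\qquad\operatorname{Re}z>0.\tag{26}$$
Write $\mathcal E=\mathcal E_{a_0}$, where $a_0\le\frac12$ is chosen below. At $z=2$, (26) gives
$$\ell=-\frac{n+6m}{8+i\tau}+O(\mathcal E).$$

*Proof of (24) at low frequencies.* A direct computation gives
$$Q\Big(m,n,-\frac{n+6m}8\Big)=-|m-n|^2-\tfrac12|n|^2 .$$
By continuity, $Q\big(m,n,-\frac{n+6m}{8+i\tau}\big)$ is uniformly negative definite for $\xi\le\xi_0$, for some absolute $\xi_0\in(0,1]$. This proves (24) in that range. Fix $a_0=\xi_0/2$.

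*Proof of (24) for $\xi\ge\xi_0$.* Let $\mu=\xi e^{\pm i\pi/6}$ be the root of $\mu^3=-i\tau$ with positive real part. Since $\operatorname{Re}\mu-a_0\ge\xi_0/3$, evaluating (26) at $z=\mu$ gives
$$n=n_*+O(\langle\xi\rangle\mathcal E),\qquad\ell=\ell_*+O(\mathcal E),$$
where
$$n_*=-(\mu+\mu^2)m,\qquad\ell_*=-\frac{3+\mu}{4+2\mu+\mu^2}\,m.$$
We have
$$|4+2\mu+\mu^2|^2=(4+\xi^2)(4+2\sqrt3\xi+\xi^2),\qquad|3+\mu|^2=9+3\sqrt3\xi+\xi^2,$$
$$\operatorname{Re}\big[(3+\mu)(4+2\bar\mu+\bar\mu^2)\big]=12+5\sqrt3\xi+\tfrac72\xi^2+\tfrac{\sqrt3}2\xi^3 .$$
Therefore
$$\begin{aligned}Q(m,n_*,\ell_*)&=\Big[17-7\sqrt3\xi-7\xi^2+\frac{24(\sqrt3\xi-3)}{4+\xi^2}\Big]|m|^2\\&=-\frac{(1+\sqrt3\xi+\xi^2)(4+7\xi^2)}{4+\xi^2}\,|m|^2\ \le\ -\langle\xi\rangle^2|m|^2 .\end{aligned}$$
Replacing $(n_*,\ell_*)$ by $(n,\ell)$ costs $O(\langle\xi\rangle|m|\mathcal E+\mathcal E^2)$. Also $\Theta\lesssim\langle\xi\rangle|m|+\mathcal E$. This proves (24).

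*Proof of (25).* The roots of $\lambda^3=-i\tau$ have real parts $0$ and $\pm\frac{\sqrt3}2\xi$.

Suppose first that $\frac{\sqrt3}2\xi\le\frac34a$. The vector $U=(u,u',u''-\phi_1)$ solves
$$U'=MU+(0,\phi_1,\phi_0),\qquad U(0)=(m,m+b,n),$$
where $M$ is a bounded matrix with these roots as eigenvalues. Thus $\|e^{xM}\|\le C(1+x)^2e^{3ax/4}$. Variation of constants and Young's inequality give (25).

Otherwise, for each root $\lambda$ put $y_\lambda=u''-\phi_1+\lambda u'+\lambda^2u$. Then
$$y_\lambda'=\lambda y_\lambda+\lambda\phi_1+\phi_0.$$
Integrate from $0$ if $\operatorname{Re}\lambda\le0$, and from $+\infty$ if $\operatorname{Re}\lambda>\frac34a$. Young's inequality gives
$$\|e^{-ax/2}y_\lambda\|_2\le C_a\,\xi\,(\Theta+\mathcal E_{a/2}).$$
Since $3u'=\sum\lambda^{-1}y_\lambda$ and $3u=\sum\lambda^{-2}y_\lambda$, (25) follows. ∎

**Proposition 7.** *For each integer $N\ge1$ there are $\epsilon_N>0$ and $C_N\ge1$ with the following property. Let $0<\epsilon\le\epsilon_N$ and $T\le\epsilon^{-N}$. Let $q$ be regular on $[0,T]$, with*
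$$\delta:=\|q_0\|_{H^{-1}}+\|g\|_{L^2(0,T)}\le\epsilon,\qquad K:=\sup_{0\le t\le T}\|q(t)\|_{H^{-1}}\le\epsilon .$$
*Then $K\le C_N\delta$.*

*Proof.* After decreasing $T$, we may assume $K=\|q(T)\|_{H^{-1}}$. Let $S$ be a large absolute constant, to be fixed before $\epsilon_N$. If $T\le S+1$, apply Proposition 4. Otherwise set
$$\theta(t)=\min\{t,\ 1,\ (T-t)/S\}\quad\text{on }[0,T],$$
and $\theta=0$ elsewhere. The function $\rho=\theta r$ solves
$$\rho_t+\rho_{xxx}=\partial_x(\theta f(r))+\theta'r,\qquad(\rho_x-\rho)(\cdot,0)=\theta(g-m^2).$$
Apply Lemma 6 to its unitary Fourier transform in $t$. Define the finite quantities
$$\mathcal T=\|\Theta\|_{L^2_\tau},\qquad D_a=\|e^{-ax}(\rho,\rho_x)\|_{L^2_{t,x}},\qquad H=\|\theta'r\|_{L^2_{t,x}}\le CK .$$

*Step 1: the traces control the solution near the boundary.* From $\|r\|_{L^\infty(I_j)}^2\lesssim\epsilon\|r\|_{H^1(I_j)}$ we get
$$\|f(r)\|_{L^2(I_j)}\lesssim\epsilon\|r\|_{H^1(I_j)},\qquad m^2\lesssim\epsilon\|r\|_{H^1(I_0)}.\tag{27}$$
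Hence $\|\mathcal E_a\|_{L^2_\tau}\le C(\delta+H+\epsilon D_a)$ for $a\le a_0$, and (25) gives
$$D_a\le C_a\big(\mathcal T+\delta+K+\epsilon D_{a/2}\big).$$
Proposition 4 on unit time intervals gives the crude bound $D_a\le C_aT^{1/2}(K+\delta)$. Iterate the displayed inequality $N$ times, then use the crude bound and $\epsilon^NT^{1/2}\le1$. The result is
$$D:=D_{a_0}\le C_N(\mathcal T+\delta+K).\tag{28}$$

*Step 2: the flux.* Let $Y(t)=\|e^{-a_0x}(r,r_x)\|_2$. Lemma 5, (21) and (27) give
$$\dot E\le Q(m,n,\ell)+C\big(|g|Y+\epsilon Y^2\big).$$
Multiply by $\theta^2$ and integrate. By Plancherel's theorem and (24),
$$\int\theta^2\dot E\,dt\le-c\mathcal T^2+C\big(H^2+\delta^2+\delta D+\epsilon D^2\big).$$
Insert (28). For $\epsilon_N$ small, the terms containing $\mathcal T$ are absorbed, leaving
$$\int\theta^2\dot E\,dt\le CH^2+C_N\mathcal R,\qquad\mathcal R:=\delta^2+\delta K+\epsilon K^2 .$$
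The coefficient of $H^2$ is absolute.

*Step 3: removing the cutoff.* Integrate by parts on the left. By Proposition 4, the interval $[0,1]$ contributes $O(\delta^2)$ to the left side and to $H^2$. By (22), with an absolute constant $C_0$,
$$S^{-2}\int_{T-S}^T(T-t-C_0)\,\|r(t)\|_2^2\,dt\le C_N\mathcal R .$$
Take $S\ge4C_0$. The region $T-t\le C_0$ contributes at least $-CK^2/S^2$. On $[T-S,T-S/2]$ the weight is at least $S/4$. Hence some $t_*$ in this interval satisfies
$$\|r(t_*)\|_2^2\le CK^2/S^2+C_N\mathcal R .$$
Now apply (18) on $[t_*,T]$:
$$K^2\le CS\big(\|r(t_*)\|_2^2+\delta^2\big)\le\frac CS K^2+C_NS\big(\delta^2+\delta K+\epsilon K^2\big).$$
Fix $S$ so that $C/S\le1/4$, and then take $\epsilon_N$ small. This gives $K\le C_N\delta$, after enlarging $C_N$. ∎

## 6. Proof of Theorem A, parts 1 and 2

Let $q$ be regular on $[0,T]$, with data of size at most $A$. Fix $N>6$ and set
$$\lambda=C_N'(1+A)^{\frac{2N}{N-6}}(1+T)^{\frac2{N-6}},\qquad\epsilon=2C_N\lambda^{-1/2}(1+A).$$
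If $C_N'$ is large enough, then $\epsilon\le\epsilon_N$ and $\lambda^3T\le\epsilon^{-N}$. Both inequalities persist for larger $\lambda$.

By (4), the data of $q^{[\lambda]}$ have size at most $\lambda^{-1/2}A$. Proposition 7 and continuity in time give
$$\sup_{0\le t\le\lambda^3T}\|q^{[\lambda]}(t)\|_{H^{-1}}\le C_N\lambda^{-1/2}A\le\epsilon/2.\tag{29}$$
Scaling back, $\|q(t)\|_{H^{-1}}\le\lambda\|q(t)\|_{(\lambda)}\le C_N\lambda A$. Taking $N$ large proves part 2 for regular solutions.

Now take any sequence of regular solutions whose data converge in $H^{-1}\times L^2(0,T)$. Choose a common large $\lambda$ with $\lambda^3T$ an integer. By (29), Proposition 4 applies to the rescaled solutions on every unit time interval. Applying it to these intervals in turn shows that the original sequence is Cauchy in $\mathcal Z_T$. Interlacing two sequences shows that the limit depends only on the limiting data.

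Since $C_c^\infty\times C_c^\infty$ is dense, this defines $\Phi$, and a diagonal argument gives its continuity. Convergence in $\mathcal Z_T$ implies convergence of $q^2$ in $L^1_{\rm loc}$ and of both traces. So the equation, the data and the bound pass to the limit. ∎

The construction also shows that $\Phi$ is compatible with scaling, with shortening the time interval, and with restarting at a later time.

## 7. Proof of Theorem A, part 3

Put $\alpha=s+1\in(0,1)$. By density and the argument of Section 6, it suffices to consider regular solutions on $[0,1]$ whose data have small size $\delta$ and converge in $H^s\times H^{\alpha/3}$. We must show that they are Cauchy in $C([0,1];H^s)$.

As in [KVZ], we measure regularity by varying $k$. Write $z^\eta(t)=z(t-\eta)$, extend $g$ by zero outside $(0,1)$, and set
$$c_k=\|q_0\|_{(k)},\qquad\omega_k=c_k+\sup_{0<\eta\le k^{-3}}\|g^\eta-g\|_{L^2(\mathbb R)},$$
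$$\mathcal K_k(u)=\inf_{u=u_0+u_1}\big(\|u_0\|_{L^2(\mathbb R_+)}+k^{-3}\|u_1\|_{H^3(\mathbb R_+)}\big).$$
Standard real interpolation and $\alpha/3<1/2$ give, with sums over $k=1,2,4,\dots$,
$$\sum k^{2\alpha}\omega_k^2\lesssim_s\|q_0\|_{H^s}^2+\|g\|_{H^{\alpha/3}}^2,\qquad\sum k^{2\alpha}\mathcal K_k(u)^2\sim_s\|u\|_{H^\alpha}^2.\tag{30}$$
We claim that
$$\sup_{0\le t\le1}\mathcal K_k(r(t))\lesssim\omega_k\qquad(k\ge1).\tag{31}$$

The claim suffices. Each $\omega_k$ is a seminorm in the data, so the first series in (30) has uniformly small tails along a convergent sequence. Since $r$ is Cauchy in $C_tL^2$, (31) makes it Cauchy in $C_tH^\alpha$. Finally, $r\mapsto r'-r+r^2$ is continuous from $H^\alpha$ to $H^s$.

*Step 1: splitting the whole-line solution.* Work on the time interval $[-1,1]$. By (6) and (14), $\sup_x\|kv_k(\cdot,x)\|_{L^2_t}\lesssim\delta$. Integrating (8) against $\tanh(x-j)$ gives
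$$\|v_k\|_V^2\lesssim c_k^2+\sup_j\int\!\!\int_{I_j}k|v_k|^3\lesssim c_k^2+\delta\|v_k\|_V^2 .$$
Thus $\|v_k\|_V\lesssim c_k$.

The difference $d=v-v_k$ satisfies
$$d_x=v-kv_k-d(v+v_k).$$
Since $c_1\le kc_k$, we get $\|d\|_{H^1}\lesssim kc_k+\delta\|d\|_{H^1}$, and so $\|d\|_{L^\infty_tH^1_x}\lesssim kc_k$. Differentiating once more, and using the $V$ bounds on $v$ and $v_k$, gives $\|d_x\|_V\lesssim kc_k$.

Let $\Pi$ be convolution in $x$ with a smooth compactly supported mollifier at scale $1/k$. The splitting $v=v_k+d$ gives
$$\|v-\Pi v\|_V+k^{-3}\|\Pi v_{xxx}\|_V+\sup_t\mathcal K_k(v(t))\lesssim c_k.\tag{32}$$

*Step 2: time translates of $v$.* Let $0<\eta\le k^{-3}$ and $0\le t\le1$. Then
$$\Pi(v-v^\eta)(t)=\int_{t-\eta}^t\big(-\Pi v_{xxx}+\partial_x\Pi f(v)\big)\,dt'.$$
By (32), the first term is $O(c_k)$ in $V$. As in (27),
$$\|f(v)\|_{L^2(I_j)}\lesssim\|v\|_{H^1(I_j)}\lesssim\|v_k\|_{H^1(I_j)}+kc_k.$$
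So the second term is $O(k\eta^{1/2}c_k+k^2\eta c_k)$ in $L^\infty_tL^2(I_j)$, and its $x$-derivative is $O(k^3\eta c_k)$ in $L^2_tL^2(I_j)$. With (32), this gives
$$\|v-v^\eta\|_V\lesssim c_k.$$

By (15), $\|(p-p^\eta)(\cdot,0)\|_{L^2(0,1)}\lesssim c_k$. Applying (14) to $p^{[k]}$ and using (4) also gives $\|p(\cdot,0)\|_{L^2(0,k^{-3})}\lesssim c_k$.

*Step 3: the remainder.* Extend $w,F,G$ by zero to $t<0$. Step 2 shows that $\|G-G^\eta\|_{L^2(0,1)}\lesssim\omega_k$.

The translate $w^\eta$ is a weak solution of (10) with zero initial datum. Its forcing and boundary datum are given by the first two formulas of (17), with $(v^\eta,w^\eta,G^\eta)$ in place of $(v,w,G)$. The proofs of (19) and (20) therefore apply, and yield
$$\|w-w^\eta\|_{L^\infty_tL^2_x}+\|F-F^\eta\|_{L^1_tL^2_x}\lesssim\omega_k\qquad(0<\eta\le k^{-3}).$$

Take $\eta=k^{-3}$ and $\bar w=\eta^{-1}\int_{t-\eta}^tw\,dt'$. Then $\|w(t)-\bar w\|_2\lesssim\omega_k$. Moreover,
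$$\eta\,\bar w_{xxx}=w^\eta(t)-w(t)+\int_0^t(F-F^\eta)\,dt'$$
is $O(\omega_k)$ in $L^2$. Telescoping back to negative times gives $\eta\|w\|_{L^\infty_tL^2_x}\lesssim\omega_k$. Hence $\eta\|\bar w\|_{H^3}\lesssim\omega_k$, and $\mathcal K_k(w(t))\lesssim\omega_k$. With (32), this proves (31). ∎

## 8. Proof of Theorem B

*The Neumann trace.* Let $q=\Phi(q_0,g)$ and $\psi\in C_c^\infty(0,T)$. The function $U(x)=\int q\psi\,dt$ satisfies
$$\Big(U''-3\int q^2\psi\,dt\Big)'=\int q\psi'\,dt .$$
Both integrals are continuous in $x$, so $U\in C^2([0,\infty))$. Define $\langle q_x(\cdot,0),\psi\rangle=U'(0)$. Integrating the displayed equation shows that this trace is continuous under convergence of solutions in $\mathcal Z_T$.

*A linear estimate.* If $F_1$ vanishes near $x=0$, then the right side of (3) also bounds $\|y_{xx}(\cdot,0)\|_{H^{-1/3}(0,1)}$. We check the three contributions.

- For $y_0$, substitute $\tau=\xi^3$ and use Plancherel's theorem.
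- For $F$, use the previous case, Minkowski's inequality, and the uniform boundedness of sharp time cutoffs on $H^{-1/3}$. In these two cases the bound is uniform in $x$, and the trace is continuous in $x$ by density.
- For $F_1$, take the Laplace transform in time with $\operatorname{Re}\zeta=1$. Away from the origin, the kernel of $(\zeta+\partial_x^3)^{-1}$ is a sum of decaying terms $\pm e^{\lambda x}/(3\lambda^2)$ with $\lambda^3=-\zeta$. Its third derivative is thus bounded by $|\zeta|^{1/3}$. Apply Minkowski's inequality and Plancherel's theorem.

*The Dirichlet-to-Neumann map.* Let $\partial_t^{1/3}$ be the causal operator with Laplace symbol $\zeta^{1/3}$. Since $1/3<1/2$, it is an isomorphism from $L^2(0,1)$ onto $H^{-1/3}(0,1)$. For regular solutions on $[0,1]$ with data of size at most $\delta\le\delta_1$, define
$$\Gamma(q_0,g)=q_x(\cdot,0)+\partial_t^{1/3}g .$$
Let $y$ be the whole-line Duhamel integral of the forcing $F$ in (17). By (5) and (13), at $x=0$,
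$$q_x=(v_{xx}-v_x)+(y_{xx}-y_x)-\partial_t^{1/3}(h-y_x+y)+2rr_x,$$
where $h=g-p(\cdot,0)+(h-G)$.

Subtract this formula for two solutions. The linear estimate, applied to (16), bounds $(v-\tilde v)_{xx}(\cdot,0)$ by $C\Delta$. The terms $v_x$ and $p$ are handled by (15). The terms containing $y$ or $h-G$ are handled by the linear estimate, (19) and (20). For $rr_x$, use (15), (18), (20) and $L^4_t\cdot L^2_t\subset L^{4/3}_t\subset H^{-1/3}$. We obtain
$$\|\Gamma(q_0,g)-\Gamma(\tilde q_0,\tilde g)\|_{H^{-1/3}}\le C\big(\delta\|g-\tilde g\|_2+\Delta\big).\tag{33}$$

By Lemma 3, $\Gamma$ extends continuously to small data in $H^{-1}\times L^2$, and the extension agrees with the trace defined above. If $q_0=\tilde q_0$, we may take $\Delta=0$. Comparison with the zero solution gives $\|\Gamma(q_0,0)\|_{H^{-1/3}}\lesssim\|q_0\|_{H^{-1}}$.

*The fixed point.* Condition (2) is equivalent to
$$g=\partial_t^{-1/3}\big(\Gamma(q_0,g)+\gamma g-\varphi\big).$$
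By (33), the right side is a contraction of a small ball in $L^2(0,1)$, provided $|\gamma|$, $\|q_0\|_{H^{-1}}$ and $\|\varphi\|_{H^{-1/3}}$ are small. The fixed point depends continuously on $(q_0,\varphi)$.

Scaling replaces $\gamma$ by $\gamma/\lambda$ and $\varphi$ by $\lambda^{-3}\varphi(\lambda^{-3}t)$. This multiplies the $\dot H^{-1/3}$ norm by $\lambda^{-1/2}$, and that norm is equivalent to the $H^{-1/3}$ norm for distributions supported in $[0,1]$. So a large $\lambda=\lambda(\gamma,R)$ gives existence and continuity with $T=\lambda^{-3}$.

If $g,\tilde g\in L^2(0,T)$ both give solutions, rescale further so that both solutions are small throughout, as in (29). The contraction estimate then gives $g=\tilde g$ on successive unit intervals. ∎

## 9. Proof of Theorem C

We adapt the mechanism of [M]. Fix a nonzero $\phi\in C_c^\infty(0,1)$ with small $L^2$ norm, and set
$$r_0^\nu=\phi\cos\nu x,\qquad q_0^\nu=(r_0^\nu)'-r_0^\nu+(r_0^\nu)^2 .$$
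As $\nu\to\infty$, $r_0^\nu\rightharpoonup0$ in $L^2$, while $q_0^\nu\rightharpoonup\phi^2/2$ in $H^{-1}$. The supports lie in a fixed compact set, so $q_0^\nu\to\phi^2/2$ strongly in $H^s$ for every $s<-1$.

Let $q^\nu$ be the regular solution on $[0,1]$ with data $(q_0^\nu,0)$. Its transform $r^\nu$ solves (10) with $F=\partial_xf(r^\nu)$ and $h=-r^\nu(\cdot,0)^2$. By (9), (12) and (18),
$$\|r^\nu\|_{X_1}\lesssim\|\phi\|_2+\|\phi\|_2\|r^\nu\|_{X_1}.$$
Thus $\|r^\nu\|_{X_1}\lesssim\|\phi\|_2$. By (27), $\partial_tr^\nu$ is bounded in $L^2_tH^{-2}(I_j)$.

By the Aubin–Lions lemma, every subsequence has a further subsequence that converges to some $r$, weakly in $L^2_tH^1_x$ and strongly in each $L^2_tC(I_j)$. The $L^4_tL^\infty_x$ bound upgrades the strong convergence to $L^3_tC(I_j)$.

We may therefore pass to the limit in the weak formulation, writing $\iint F\psi=-\iint f(r^\nu)\psi_x$. The limit $r$ solves the same nonlinear problem with zero initial datum, and $\|r\|_{X_1}\lesssim\|\phi\|_2$. Lemma 2 gives $\|r\|_{X_1}\lesssim\|r\|_{X_1}^2$, so $r=0$.

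Consequently $q^\nu=r^\nu_x-r^\nu+(r^\nu)^2\to0$ in distributions. But the solution with data $(\phi^2/2,0)$ is nonzero on every interval $(0,T)$. This proves the Dirichlet assertion.

Since $q^\nu(\cdot,0)=0$, the Robin data of $q^\nu$ are $\varphi_\nu=q^\nu_x(\cdot,0)$ for every $\gamma$. They are bounded in $H^{-1/3}(0,1)$ by (33). Let $\chi\in C_c^\infty([0,\infty))$ equal $1$ near $0$. By (7) and (23),
$$\varphi_\nu=\frac d{dt}\int\chi r^\nu\,dx-\int\chi'\big(r^\nu_{xx}-f(r^\nu)\big)\,dx-r^\nu(\cdot,0),$$
which tends to $0$ in distributions. By compactness, $\varphi_\nu\to0$ in $H^{s/3}(0,1)$ for $s<-1$.

So the Robin data converge to $(\phi^2/2,0)$, whose solution is nonzero on every interval $(0,T)$, while $q^\nu\to0$. ∎
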